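# A trichotomy for expansions of the real field by closed sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Friedman, Kurdyka, Miller and Speissegger constructed a Cantor set $K$ such that $(\mathbb R,+,\cdot,K)$ defines a Borel isomorph of $(\mathbb R,+,\cdot,\mathbb N)$, while each of its definable subsets of $\mathbb R$ has interior or is Hausdorff null. We prove that both conclusions hold in *every* expansion of the real field by closed sets, of any arities, that defines a non-Borel set and does not define $\mathbb N$. We also extend their existence theorem from o-minimal base structures to all expansions by countably many closed sets that do not define $\mathbb N$. This settles two of their questions, and it proves, over the real field, the conjecture that the open core is noiseless whenever $\mathbb N$ is not definable.

## 1. Introduction

Let $\overline{\mathbb R}=(\mathbb R,+,\cdot)$. "Definable" allows real parameters; "$\emptyset$-definable" does not. A *closed expansion* is an expansion of $\overline{\mathbb R}$ by any collection of closed subsets of the spaces $\mathbb R^n$. Up to interdefinability, this includes all expansions by open sets and all o-minimal expansions. A *Cantor set* is a nonempty compact subset of $\mathbb R$ without interior or isolated points.

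An expansion of $\overline{\mathbb R}$ is *noiseless* if every definable subset of $\mathbb R$ has interior or is nowhere dense. It *defines a Borel isomorph of* $(\overline{\mathbb R},\mathbb N)$ if there is a Borel injection $g:\mathbb R\to\mathbb R$ under which $\mathbb R$, $\mathbb N$ and the graphs of $+$ and $\cdot$ have definable images. We call such a structure *rich*. Since $(\overline{\mathbb R},\mathbb N)$ defines all projective sets [K, 37.6], a rich structure defines sets at every projective level.

### Previous results

- Friedman, Kurdyka, Miller and Speissegger [FKMS, Theorems A and B] constructed a Cantor set $K$ such that $(\overline{\mathbb R},K)$ is rich and, for every exponentially bounded o-minimal $\mathfrak R$, every subset of $\mathbb R$ definable in $(\mathfrak R,K)$ has interior or is Hausdorff null. They also treated countable families of o-minimal structures in countable languages.

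- Hieronymi [H] found a Cantor set $K$ such that every set definable in $(\overline{\mathbb R},K)$ is Borel. He left open two questions from [FKMS], and suggested that the first has a positive answer.

  **(Q1)** Are there a closed $E\subseteq\mathbb R$ and an $n$ such that $(\overline{\mathbb R},E)$ defines a non-Borel set, yet all its definable sets are $\boldsymbol\Sigma^1_n$?

  **(Q2)** Is there a Cantor set $K$ such that all sets definable in $(\overline{\mathbb R},K)$ are boolean combinations of $F_\sigma$ sets?

- Hieronymi and Miller [HM] proved that if $\mathbb N$ is not definable, then topological and Assouad dimension agree on *projections of closed definable sets*; see also [FHW]. Whether they agree on all definable sets was left open even for the structures of [FKMS] and [H].

- It was conjectured that every closed expansion not defining $\mathbb N$ is noiseless; this is the real-field case of [W, Conjecture 1]. It was known for expansions by closed subsets of $\mathbb R$ and by zero-dimensional closed sets; see [FM] and [W].

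### New results

**Theorem 1.** *Every closed expansion $\mathfrak R$ satisfies exactly one of the following.*

1. *Every definable set is Borel.*
2. *$\mathfrak R$ defines a Borel isomorph of $(\overline{\mathbb R},\mathbb N)$, and every nonempty definable subset of $\mathbb R$ has interior or has Assouad dimension $0$.*
3. *$\mathfrak R$ defines $\mathbb N$.*

Sets of Assouad dimension $0$ are nowhere dense and Hausdorff null. Thus the behavior that [FKMS] obtained for specially constructed sets is the only one possible between cases 1 and 3. Theorem 1 combines the next two results.

**Theorem 2.** *A closed expansion that does not define $\mathbb N$ is noiseless. Moreover, topological and Assouad dimension agree on all its definable sets.*

**Theorem 3.** *Let $\mathfrak R$ be a closed expansion. If $\mathfrak R$ defines no Cantor set, then every definable set is Borel. If $\mathfrak R$ defines a Cantor set and is not rich, then every definable set is a boolean combination of definable $F_\sigma$ sets.*

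So the answer to (Q1) is **no**. The answer to (Q2) is **yes**: Theorem 3 applies to the Cantor set of [H].

The last theorem contains [FKMS, Theorem B] and extends it beyond o-minimality.

**Theorem 4.** *Let $\mathfrak R_0,\mathfrak R_1,\dots$ be expansions of $\overline{\mathbb R}$, each by countably many closed sets, none of which defines $\mathbb N$. There is a Cantor set $K$ with the following properties.*

1. *$(\overline{\mathbb R},K)$ defines a Borel isomorph of $(\overline{\mathbb R},\mathbb N)$.*
2. *If $\mathfrak R$ is some $\mathfrak R_i$, or any exponentially bounded o-minimal expansion of $\overline{\mathbb R}$, then $(\mathfrak R,K)$ is noiseless, and topological and Assouad dimension agree on all its definable sets.*

The hypothesis that no $\mathfrak R_i$ defines $\mathbb N$ is clearly necessary. The restriction to countably many $\mathfrak R_i$ cannot be dropped either (Remark 6.4).

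## 2. Notation and quoted results

Put $I=[0,1]$. We use the sup norm, with $\operatorname{dist}(x,\emptyset)=\infty$. Boxes are nonempty and open, and paths have domain $[0,1]$. The fiber of $Z$ over $v$ is $Z_v$. A *gap* of a compact subset of $\mathbb R$ is a bounded component of its complement.

We write $\operatorname{ind}A$ for topological dimension. We write $\dim A$ for the largest $d$ such that some coordinate projection of $A$ to $\mathbb R^d$ has interior, with $\dim\emptyset=-\infty$. The structure $(\mathfrak R,E)^\#$ is the expansion of $\mathfrak R$ by all subsets of all powers $E^n$.

A set is $\mathrm D_\Sigma$ if it is the union of a definable increasing family $(F^r)_{r>0}$ of compact sets. We use the following facts about expansions of $\overline{\mathbb R}$.

**(F1)** [HM, §2] Open and closed definable sets are $\mathrm D_\Sigma$. The class $\mathrm D_\Sigma$ is closed under finite unions, finite intersections, products and projections.

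**(F2)** [HM, 2.8] A closed expansion that is not o-minimal defines an infinite closed discrete subset of $\mathbb R$.

**(F3)** [FHW, Theorems C, D, E] Suppose $\mathbb N$ is not definable. Then every $\mathrm D_\Sigma$ set without interior is nowhere dense. Also $\operatorname{ind}f(A)\le\operatorname{ind}A$ for every $\mathrm D_\Sigma$ set $A\subseteq\mathbb R^n$ and every continuous definable $f:\mathbb R^n\to\mathbb R$.

**(F4)** [HM, 1.1 and 1.5] In a noiseless structure, every definable $A\subseteq\mathbb R^n$ has interior or is nowhere dense, and $\dim\operatorname{cl}A=\dim A$. If $\operatorname{ind}\ge\dim$ on all definable sets, then $\operatorname{ind}$, $\dim$ and Assouad dimension agree on all definable sets.

**(F5)** [FKMS, §2] There is a Cantor set $K_0$ such that $(\mathfrak R,K_0)^\#$ does not define $\mathbb N$ for any exponentially bounded o-minimal $\mathfrak R$. Every o-minimal $\mathfrak R$ in a countable language has an expansion by a Cantor set that does not define $\mathbb N$.

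We also use two general theorems.

**(F6)** (Kuratowski–Fort) An upper semicontinuous map from a Polish space to the compact subsets of $I^l$ is continuous in the Hausdorff metric at a dense set of points. Here $\emptyset$ has distance $1$ from every nonempty set.

**(F7)** (Blass [B]) If the $m$-element subsets of a Cantor set are partitioned into finitely many Borel classes, then the $m$-element subsets of some Cantor subset lie in at most $(m-1)!$ classes.

## 3. A criterion for noiselessness

This section isolates a topological property of sets that is preserved by both complement and projection.

Let $Z\subseteq I^k\times I$, and let $u:T\to I^k$ be continuous. A *lift of $u$ to $Z$* is a continuous $y:T\to I$ with $(u(t),y(t))\in Z$ for all $t$.

We say that $Z$ is *laminated off* $N\subseteq I^k$ if $I^k\times\{0,1\}\subseteq Z$ and the following holds: for every path $u$ in $I^k\setminus N$, every $t_0$ and every $y_0\in Z_{u(t_0)}$, there is exactly one lift $y$ of $u$ to $Z$ with $y(t_0)=y_0$. In particular, distinct lifts of $u$ never meet.

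Put
$$Z^+=\{(v,s,y)\in I^k\times I\times I:\ (v,y)\in Z\text{ or }y=s\}.$$

A *system* consists of nonempty families $\mathcal I_k$ ($k\ge1$) of compact nowhere dense subsets of $I^k$, each closed under finite unions, such that:

- **(S1)** The diagonal of $I^2$ is in $\mathcal I_2$, and $Z\in\mathcal I_{k+1}$ implies $Z^+\in\mathcal I_{k+2}$.
- **(S2)** Every member of $\mathcal I_{k+1}$ is contained in a member of $\mathcal I_{k+1}$ that is laminated off a member of $\mathcal I_k$.

Fix a system. Call $A\subseteq I^n$ *rigid* if for all $k\ge1$ and $Z\in\mathcal I_{k+1}$ there is $N\in\mathcal I_k$ with this property: whenever $x_1,\dots,x_n$ are lifts to $Z$ of one path in $I^k\setminus N$, the truth value of $(x_1(t),\dots,x_n(t))\in A$ is independent of $t$. We call $N$ a *witness for* $(A,Z)$. It remains a witness if $N$ is enlarged or $Z$ is shrunk.

**Proposition 3.1.** *Rigid sets are closed under boolean operations, under permuting, identifying and adding variables, and under projection. A rigid subset of $I$ has nowhere dense boundary.*

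*Proof.* For the last claim, take $Z$ to be the diagonal. The boundary then lies in any witness. Among the closure properties, only projection needs an argument.

Let $A\subseteq I^n\times I$ be rigid and let $Z\in\mathcal I_{k+1}$. Choose a witness $M\in\mathcal I_{k+1}$ for $(A,Z^+)$. By (S2), we may assume that $M$ is laminated off some $N_1\in\mathcal I_k$. Let $N_2$ be a witness for $(A,Z\cup M)$.

Let $u$ be a path avoiding $N_1\cup N_2$, let $x=(x_1,\dots,x_n)$ be lifts of $u$ to $Z$, and suppose $(x(t_0),y_0)\in A$. It suffices to find a path $y$ with $(x(t),y(t))\in A$ for all $t$.

If $y_0\in M_{u(t_0)}$, take the lift $y$ of $u$ to $M$ through $y_0$. It works by the choice of $N_2$.

Otherwise $y_0$ lies in a gap of $M_{u(t_0)}$. Let $a<b$ be the lifts of $u$ to $M$ through the endpoints of this gap. No point of any $M_{u(t)}$ lies strictly between $a(t)$ and $b(t)$, since the lift through such a point would also lie strictly between them at $t_0$. Choose $\lambda\in(0,1)$ such that $y=(1-\lambda)a+\lambda b$ satisfies $y(t_0)=y_0$. Then $(u,y)$ is a path avoiding $M$, and $x_1,\dots,x_n,y$ are lifts of it to $Z^+$. So $y$ works by the choice of $M$. ∎

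**Corollary 3.2.** *Let $\mathfrak R$ be a closed expansion in which every $\emptyset$-definable compact subset of every $I^n$ is rigid. Let $\mathfrak R'$ be an expansion of $\mathfrak R$ by rigid sets. Then every subset of $I^n$ that is $\emptyset$-definable in $\mathfrak R'$ is rigid.*

*Proof.* Let $\tau:\mathbb R\to(0,1)$ be a homeomorphism $\emptyset$-definable in $\overline{\mathbb R}$, applied coordinatewise. Equality, the sets $(0,1)^n$ and the graph of $\tau|_I$ are rigid. So $A\subseteq I^n$ is rigid if and only if $\tau(A)$ is.

If $C$ is a closed primitive relation, including the graph of $+$ or $\cdot$, then $\tau(C)=\operatorname{cl}(\tau(C))\cap(0,1)^n$ is rigid. By Proposition 3.1 and induction on formulas, $\tau(A)$ is rigid for every $A$ that is $\emptyset$-definable in $\mathfrak R'$. ∎

## 4. Proof of Theorem 2

The o-minimal case follows from cell decomposition and (F4). So throughout this section, $\mathfrak R$ is a closed expansion that is not o-minimal and does not define $\mathbb N$.

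By (F2), there is a definable $\Delta\subseteq(0,1]$ that is the range of a sequence strictly decreasing to $0$. We use $\Delta$ to sort gaps by length; compare the use of such sets for d-minimal structures in [FH]. Call a subset of $I^k$ *small* if it is definable, compact and nowhere dense.

**Lemma 4.1.**

*(a) The union of a definable family $(X_\varepsilon)_{\varepsilon\in\Delta}$ of nowhere dense subsets of $I^k$ is nowhere dense.*

*(b) A definable upper semicontinuous map from an open $U\subseteq I^k$ to the compact subsets of $I^l$ has a nowhere dense set of discontinuities.*

*Proof.* (a) The set $\bigcup_\varepsilon\operatorname{cl}X_\varepsilon$ is $\mathrm D_\Sigma$, and it has no interior by the Baire category theorem. Apply (F3).

(b) The set where the oscillation is at least $\varepsilon$ is closed in $U$ and has no interior by (F6). Apply (a). ∎

Let $Z\subseteq I^{k+1}$ be small and contain $I^k\times\{0,1\}$. For $\varepsilon\in\Delta$, let $G_\varepsilon(v)\subseteq I^2$ be the finite set of endpoint pairs of the gaps of $Z_v$ of length at least $\varepsilon$. Define $N(Z)$ as the closure of the set of $v\in I^k$ at which one of the following holds:

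1. $Z_v$ has interior;
2. the map $w\mapsto Z_w$ is discontinuous at $v$;
3. $G_\varepsilon$ is discontinuous at $v$ for some $\varepsilon\in\Delta$.

**Lemma 4.2.** *The set $N(Z)$ is small, and $Z$ is laminated off $N(Z)$. More generally, the unique lifting property holds for every continuous $u:T\to I^k\setminus N(Z)$ with $T$ connected.*

*Proof.* For each interval $J$, the set $\{v:J\subseteq Z_v\}$ is closed and has no interior. Finitely many such sets cover the set of $v$ for which $Z_v$ contains an interval of length $\varepsilon$. By Lemma 4.1(a), condition 1 defines a nowhere dense set.

The map $v\mapsto Z_v$ is upper semicontinuous. By Lemma 4.1(b), it is continuous on a definable dense open set $U$. Over $U$, a limit of gaps of length at least $\varepsilon$ is again such a gap. So $G_\varepsilon|_U$ is upper semicontinuous. Both parts of Lemma 4.1 now show that $N(Z)$ is small.

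Let $u$ be as stated. A *moving gap* is a pair of continuous functions $a,b:T\to I$ such that $(a(t),b(t))$ is a gap of $Z_{u(t)}$ for all $t$. The finite set $G_\varepsilon(u(t))$ varies continuously, and its points are at least $\varepsilon$ apart. Hence its cardinality is constant, and its $j$-th member from the left varies continuously. So every gap of every $Z_{u(t)}$ lies on a moving gap.

For two moving gaps $(a,b)$ and $(a',b')$, the three closed sets
$$\{t:a(t)=a'(t),\ b(t)=b'(t)\},\qquad \{t:b(t)\le a'(t)\},\qquad \{t:b'(t)\le a(t)\}$$
partition $T$. Thus one of them is $T$.

Now fix $y_0\in Z_{u(t_0)}$. Let $y^-$ be the pointwise supremum of $0$ and the functions $b$, over moving gaps with $b(t_0)\le y_0$. Let $y^+$ be the pointwise infimum of $1$ and the functions $a$, over all other moving gaps. Then $y^-\le y^+$. The interval $[y^-(t),y^+(t)]$ meets no gap, so it lies in $Z_{u(t)}$, which has no interior. Hence $y^-=y^+$. This function is both lower and upper semicontinuous, so it is a lift through $y_0$.

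Any lift through $y_0$ stays on the same side of each moving gap, since $T$ is connected. It therefore lies between $y^-$ and $y^+$, which proves uniqueness. ∎

For small $Z\subseteq I^{k+1}$ and continuous definable $f:I^n\to I$, put
$$f[Z]=\{(v,f(x)):v\in I^k,\ x\in (Z_v)^n\}\ \cup\ \bigl(I^k\times(\Delta\cup\{0,1\})\bigr).$$
This set is compact and definable. For a dense set of $v$, the fiber $Z_v$ has no interior, so $\operatorname{ind}(Z_v)^n\le0$. Extend $f$ to $\mathbb R^n$ by retracting onto $I^n$. Then (F3) shows that $f[Z]_v$ has no interior for these $v$. So $f[Z]$ is small, and we may define $N(Z,f)=N(f[Z])$.

**Lemma 4.3.** *Let $x=(x_1,\dots,x_n)$ be lifts to $Z$ of a path avoiding $N(Z,f)$. For each $c\in\Delta\cup\{0\}$, the sign of $f(x(t))-c$ (negative, zero or positive) is independent of $t$.*

*Proof.* Both $f\circ x$ and the constant $c$ are lifts to $f[Z]$. By Lemma 4.2, they coincide or never meet. ∎

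By Lemma 4.2, the small sets form a system. Every nonempty compact definable $\Gamma\subseteq I^n$ is rigid, by Lemma 4.3 with $f=\operatorname{dist}(\cdot,\Gamma)$ and $c=0$. Apply Corollary 3.2 after adding all singletons as predicates. We find that **every definable subset of every $I^n$ is rigid**. By Proposition 3.1, $\mathfrak R$ is noiseless.

It remains to compare dimensions.

**Lemma 4.4.** *Let $k\ge1$, and let $A\subseteq I^k\times I^l$ be definable. If the projection of $A$ to $I^k$ has interior, then $A$ contains the graph of a continuous map on a box in $I^k$.*

*Proof.* We use induction on $l$, for all $k$. The case $l=0$ is trivial. For $j\le l$, put $A^j=\{(v,y_j):(v,y)\in A\}$. If some $A^j$ has interior, apply the inductive hypothesis with base coordinates $(v,y_j)$, and then fix $y_j$.

Otherwise, every $\operatorname{cl}A^j$ is small by (F4). Let $Z$ be the union of these closures and the graphs of the functions $0,1,v_1,\dots,v_k$ on $I^k$. Choose a box $B$ in the projection of $A$ that avoids both $N(Z)$ and a witness for $(A,Z)$. Fix $(v,y)\in A$ with $v\in B$.

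Lemma 4.2 gives continuous functions $\sigma_j:B\to I$, with graphs in $Z$, such that $\sigma_j(v)=y_j$. For any path $u$ in $B$, its coordinates and the functions $\sigma_j\circ u$ are lifts of $u$ to $Z$. By rigidity, the graph of $(\sigma_1,\dots,\sigma_l)$ lies in $A$. ∎

Lemma 4.4 gives $\operatorname{ind}\ge\dim$ on definable subsets of cubes. Using $\tau$, the same holds for all definable sets. Now (F4) completes the proof of Theorem 2. ∎

## 5. Proofs of Theorems 3 and 1

### The case without a Cantor set

Suppose that the closed expansion $\mathfrak R$ defines no Cantor set. Then it does not define $\mathbb N$, so it is noiseless.

Every nonempty definable $X\subseteq\mathbb R$ has interior or an isolated point. Otherwise $\operatorname{cl}X$ would be perfect and nowhere dense, and its intersection with a suitable compact interval would be a definable Cantor set.

Let $A\subseteq\mathbb R^{n+1}$ be definable and Borel. Its projection to $\mathbb R^n$ is therefore
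$$\bigcup_{q\in\mathbb Q}\{x:(x,q)\in A\}\ \cup\ \bigcup_J\{x:|A_x\cap J|=1\},$$
where $J$ ranges over rational open intervals. By Luzin's theorem on sets of unicity [K, 18.11], this set is coanalytic. It is also analytic, hence Borel by Souslin's theorem [K, 14.11]. By induction on formulas, every definable set is Borel.

### The case with a Cantor set

Now suppose that $\mathfrak R$ defines a Cantor set $K$. The first lemma is a version of the coding of Hieronymi and Walsberg [HW].

**Lemma 5.1.** *There are a definable unbounded set $D=\{d_0<d_1<\cdots\}\subseteq(0,\infty)$, a definable compact $P\subseteq K$, and a homeomorphism $p\mapsto[p]$ from $P$ onto the power set $2^D$, such that the relation $d\in[p]$ is definable.*

*Proof.* The gaps of length at least $1/r$ cut $K$ into finitely many clopen sets, the *$r$-pieces*. These partitions are uniformly definable. They refine as $r$ grows, and their mesh tends to $0$.

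Choose $d_0>0$ such that $K$ is a single $d_0$-piece, and put $a_0=\min K$. Suppose $a_n$ is the least point of a $d_n$-piece. Choose $s>d_n+1$ such that every $d_n$-piece contains at least two $s$-pieces. Let $J$ be the $s$-piece of $a_n$. Let $d_{n+1}$ be the least $r>s$ at which $J$ splits, and let $a_{n+1}$ be the least point of the last $d_{n+1}$-piece in $J$.

The $a_n$ increase strictly to some $a\in K$. For $d_n\le r<d_{n+1}$, the least point of the $r$-piece of $a$ is $a_n$. Thus $d_1,d_2,\dots$ are the jumps of a definable function, and $D$ is definable.

Let $P$ consist of the $p\in K$ such that, for every $n$, the $d_{n+1}$-piece of $p$ is the first or the last one inside its $d_n$-piece. Put $d_n\in[p]$ when it is the last. ∎

We may therefore use arbitrary subsets of $D$ as parameters of definable families. From now on, assume also that **$\mathfrak R$ is not rich**.

We prove an analogue of McNaughton's theorem [M], which implies that $\omega$-regular languages are boolean combinations of $F_\sigma$ sets. The idea that a dichotomy should hold here was suggested by the undecidability results of [BKSZ] for extensions of the $\omega$-regular languages.

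Given a definable family $(R_z)$ of binary relations on $D$, call finite sets $X,Y\subseteq D$ *matched* if some $R_z\cap(X\times Y)$ is the graph of a bijection $X\to Y$. Write $X<Y$ for $\max X<\min Y$.

**Lemma 5.2.** *For every such family there are $\ell\ge1$ and an infinite $S\subseteq D$ such that no two $\ell$-element subsets $X<Y$ of $S$ are matched.*

*Proof.* Suppose not. Color each $2\ell$-element set by whether its lower half is matched with its upper half. Ramsey's theorem gives infinite sets $S_1\supseteq S_2\supseteq\cdots$ such that any two $\ell$-element subsets $X<Y$ of $S_\ell$ are matched.

Choose blocks $B_1<B_2<\cdots$ with $B_n=\{b_{n,1}<\dots<b_{n,n}\}\subseteq S_n$. The sets $B=\bigcup_nB_n$ and $M=\{b_{n,n}:n\ge1\}$ are definable, and hence so is the partition into blocks.

For $i,j<n$, the block $B_i$ is matched with $\{b_{n,1},\dots,b_{n,j}\}$ exactly when $i=j$. Therefore
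$$b_{n,j}\mapsto(b_{j,j},b_{n,n})$$
is a definable bijection from $B$ onto $\{(c,c')\in M^2:c\le c'\}$. Every subset of $B$ is definable, so every binary relation on $M$ is definable. In particular, the two coordinate functions of a bijection $M\to M^2$ are definable. Hence every relation on $M$, of any arity, is definable.

Identify $M$ with the ordered field $\mathbb Q$ by any bijection. Let $g(x)\in P$ be the code of the cut $\{q\in\mathbb Q:q<x\}$. Then $g$ is a Borel injection. The usual definitions by Dedekind cuts define the images under $g$ of $\mathbb R$, $\mathbb N$, $+$ and $\cdot$. So $\mathfrak R$ is rich, a contradiction. ∎

Let $\mathcal B$ be the class of boolean combinations of $\mathrm D_\Sigma$ sets. By (F1), each member is a finite union of differences $F\setminus G$ of $\mathrm D_\Sigma$ sets. We write $F=\bigcup_rF^r$ and $G=\bigcup_rG^r$ as definable increasing unions of compact sets.

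**Lemma 5.3.** *If $A\subseteq\mathbb R^{n+1}$ is in $\mathcal B$, then so is $\{x:\exists d\in D\ (x,d)\in A\}$.*

*Proof.* We may assume $A=F\setminus G$. For $i,c\in D$, let $C_{i,c}$ be the set of $x$ such that every $d\in D$ with $d\le i$ satisfies
$$(x,d)\in G^c\quad\text{or}\quad\operatorname{dist}((x,d),F^i)\ge1/c.$$
(Here $G^c$ is the member of the family $(G^r)$ with $r=c$.) These sets are closed, decreasing in $i$ and increasing in $c$. The complement of the set in the lemma is $B=\bigcap_i\bigcup_cC_{i,c}$.

Put $h_{x,c}(i)=1/\operatorname{dist}(x,C_{i,c})\in[0,\infty]$. This is continuous in $x$. Apply Lemma 5.2 to the family
$$R_{x,c,Y}(i,y)\iff y\text{ is the least element of }Y\text{ greater than }h_{x,c}(i),$$
where $Y\subseteq D$. We obtain $\ell$ and $S$.

An *$m$-ladder for $x$* is a sequence $y_0<\dots<y_m$ in $S$ such that, for each $j=1,\dots,m$, some $i_j\in S$ with $i_j\le y_0$ satisfies
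$$y_{j-1}<h_{x,y_0}(i_j)<y_j.$$
There are no $\ell$-ladders, because $\{i_1,\dots,i_\ell\}$ would be matched with $\{y_1,\dots,y_\ell\}$. Define
$$L_m=\{x:\forall i\in S\text{ there is an $m$-ladder for $x$ with }y_0\ge i\},$$
$$L'_m=\{x:\forall i\in S\text{ there is an $m$-ladder for $x$ with }y_0\ge i\text{ and }h_{x,y_0}(i)>y_m\}.$$
For fixed $i$, both conditions are open in $x$. Since $S$ is definable, closed and discrete, the complements of $L_m$ and $L'_m$ are projections of closed definable sets. So it suffices to prove
$$B=\bigcup_{m<\ell}(L'_m\setminus L_{m+1}).$$

Let $x\in B$. Since $L_0=\mathbb R^n$ and $L_\ell=\emptyset$, we have $x\in L_m\setminus L_{m+1}$ for some $m<\ell$. For each $i$, we have $h_{x,c}(i)=\infty$ for all large $c$. Hence $x\in L'_m$.

Conversely, let $x\in L'_m\setminus L_{m+1}$. For large $i\in S$, no $(m+1)$-ladder for $x$ has $y_0\ge i$. For such an $i$, take the $m$-ladder given by $x\in L'_m$. If $h_{x,y_0}(i)$ were finite, any element of $S$ above it would extend the ladder. So $x\in C_{i,y_0}$. This holds for arbitrarily large $i$, so $x\in B$. ∎

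**Lemma 5.4.** *The class $\mathcal B$ is closed under projection.*

*Proof.* Consider $F\setminus G\subseteq\mathbb R^{n+1}$. By Lemma 5.3, it suffices to show that
$$W=\{(x,r)\in\mathbb R^n\times D:\exists y\ (x,y)\in F^r\setminus G\}$$
is in $\mathcal B$.

For $w=(x,r)$, call $X\subseteq D$ *$w$-good* if there is $y$ such that $(x,y)\in F^r$ and
$$\operatorname{dist}((x,y),G^s)\ge1/t\qquad\text{for all }s<t\text{ in }X.$$
Subsets of $w$-good sets are $w$-good. By compactness of $F^r$, a set is $w$-good if all its finite subsets are, and for fixed $X$ goodness is a closed condition on $w$. If some infinite set is $w$-good, then $w\in W$.

Apply Lemma 5.2 to the family
$$R_{w,H,V}(s,t)\iff t\text{ is the least element of }V\text{ such that }H\cup(V\cap[s,t])\text{ is not $w$-good},$$
where $H,V\subseteq D$. We obtain $\ell$ and $S$. Write $\forall^\infty s$ for "for all sufficiently large $s\in D$". We claim that
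$$w\in W\iff\forall^\infty s_1\cdots\forall^\infty s_\ell\ \ \{s_1,\dots,s_\ell\}\text{ is $w$-good}.\tag{1}$$
The right side arises from a closed definable condition by boolean operations and $2\ell$ quantifiers over $D$. So (1) and Lemma 5.3 finish the proof.

If $y$ witnesses $w\in W$, then $(x,y)$ has positive distance from every $G^s$. This gives the forward implication.

For the converse, fix a nonprincipal ultrafilter $\mathcal U$ on $S$; it need not be definable. Write $\mathcal Us$ for "for $\mathcal U$-almost all $s$". For finite $H\subseteq D$, let $\Phi_m(H)$ be the statement
$$\mathcal Us_1\cdots\mathcal Us_m\quad H\cup\{s_1,\dots,s_m\}\text{ is $w$-good}.$$

We show that $\Phi_\ell(H)$ implies $\Phi_{\ell+1}(H)$. Suppose the first holds and the second fails. As in the ultrafilter proof of Ramsey's theorem, choose $v_1<v_2<\cdots$ in $S$, each in the finitely many $\mathcal U$-large sets determined by the earlier choices. This gives a set $V=\{v_1,v_2,\dots\}$ such that, for $X\subseteq V$, the set $H\cup X$ is $w$-good if $|X|=\ell$ and is not $w$-good if $|X|=\ell+1$. Then $R_{w,H,V}$ sends $v_j$ to $v_{j+\ell}$. So $\{v_1,\dots,v_\ell\}$ and $\{v_{\ell+1},\dots,v_{2\ell}\}$ are matched, a contradiction.

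Consequently, $\Phi_\ell(H)$ implies $\Phi_\ell(H\cup\{s\})$ for some $s$ above $H$. The right side of (1) implies $\Phi_\ell(\emptyset)$. Iterating, we obtain an infinite set all of whose finite subsets are $w$-good. Hence $w\in W$. ∎

The class $\mathcal B$ contains all closed definable sets. It is closed under boolean operations, products, permutations of coordinates and projections. Since $\mathfrak R$ is a closed expansion, $\mathcal B$ contains every definable set. This proves Theorem 3. ∎

*Proof of Theorem 1.* If cases 1 and 3 both fail, then Theorems 3 and 2 give case 2. The cases are mutually exclusive: cases 2 and 3 yield non-Borel definable sets, and case 3 makes $\mathbb Q$ definable, which has no interior and has Assouad dimension $1$. ∎

## 6. Proof of Theorem 4

We follow Friedman's strategy from [FKMS, §3] of controlling only the countably many $\emptyset$-definable families. Theorem 2 will then deal with parameters.

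**Lemma 6.1.** *Let $\mathfrak R$ be as in Section 4. Let $Z\subseteq I^m\times I^k$ be definable, with $m,k\ge1$ and every fiber $Z_q$ nowhere dense.*

*(a) $Z$ is contained in a definable $\sigma$-compact subset of $I^m\times I^k$ with nowhere dense fibers.*

*(b) Every box $V\subseteq I^k$ has a finite set $\mathcal V$ of sub-boxes such that each $Z_q$ misses a member of $\mathcal V$.*

*Proof.* We find finitely many definable pairs $(O,C)$, with $O\subseteq I^m$ open and $C\subseteq I^{m+k}$ compact, such that:

- $C_q$ is nowhere dense for all $q\in O$;
- whenever $Z_q\ne\emptyset$, one of the pairs has $q\in O$ and $Z_q\subseteq C_q$.

Let $Q$ be the projection of $Z$ to $I^m$. We use induction on $d=\dim Q$, the case $Q=\emptyset$ being trivial.

First, $\dim Z<d+k$. Otherwise $Z$ has a projection with interior onto $d$ of the $q$-coordinates, say $v$, together with all $k$ fiber coordinates $y$. Lemma 4.4 gives a continuous map $q(v,y)$ on a box $B\times B'$ such that $(q(v,y),y)\in Z$ and the chosen $d$ coordinates of $q(v,y)$ are $v$.

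Fix $v_0\in B$. The map $q(v_0,\cdot)$ is not constant, since no fiber of $Z$ contains $B'$. So $q_j(v_0,y)<\alpha<\beta<q_j(v_0,y')$ for some further coordinate $j$ and some $y,y',\alpha,\beta$. These inequalities persist for $v$ near $v_0$. By the intermediate value theorem, the projection of $Q$ onto the coordinates $(v,q_j)$ has interior. This contradicts $\dim Q=d$.

Put $C=\operatorname{cl}Z$. By (F4), $\dim C<d+k$. The set $Q'=\{q:C_q\text{ has interior}\}$ is the union, over rational boxes $V$, of the compact sets $\{q:V\subseteq C_q\}$. Each of these has $\dim<d$. By the Baire category theorem and (F4), $\dim\operatorname{cl}Q'<d$. Take the pair $(I^m\setminus\operatorname{cl}Q',C)$, and apply the inductive hypothesis to $Z\cap(\operatorname{cl}Q'\times I^k)$.

For (a), take the union of the sets $C\cap(O\times I^k)$.

For (b), fix a pair $(O,C)$. For $\varepsilon\in\Delta$, the set
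$$Q_\varepsilon=\{q\in I^m:\operatorname{dist}(y,C_q)\le\varepsilon\text{ for all }y\in V\}$$
is compact. Suppose that every $Q_\varepsilon$ meets $O$. Among the points of $Q_\varepsilon$ farthest from $I^m\setminus O$, let $q_\varepsilon$ be lexicographically least. Then $(C_{q_\varepsilon})_{\varepsilon\in\Delta}$ is a definable family of nowhere dense sets whose union is dense in $V$. This contradicts Lemma 4.1(a).

There are only finitely many pairs. So for some $\varepsilon>0$, each $Z_q$ misses the $\varepsilon$-ball about some point of $V$. Let $\mathcal V$ be a grid subdivision of $V$ of mesh less than $\varepsilon$. ∎

**Lemma 6.2.** *Let $\mathcal Z$ be a countable collection of sets as in Lemma 6.1, possibly definable in different structures. Every Cantor set in $I$ contains a Cantor set $E$ such that $\bigcup_{q\in E^m}Z_q$ is nowhere dense for each $Z\subseteq I^m\times I^k$ in $\mathcal Z$.*

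*Proof.* By Lemma 6.1(a), we may assume that each $Z$ is $\sigma$-compact.

Fix $Z\in\mathcal Z$, a box $V\subseteq I^k$, and Cantor sets $P_1,\dots,P_s\subseteq I$. We claim that there are Cantor sets $P_i'\subseteq P_i$ and a sub-box of $V$ that misses $Z_q$ for all $q\in(\bigcup_iP_i')^m$.

Choose homeomorphisms $h_i:P_1\to P_i$. For an $m$-element set $c\subseteq P_1$, let $Y_c$ be the union of the $Z_q$ with $q\in(\bigcup_ih_i(c))^m$. It is a union of at most $(sm)^m$ fibers. Apply Lemma 6.1(b) to the definable family of all unions of $(m-1)!\,(sm)^m$ fibers of $Z$, and let $\mathcal V$ be the resulting finite set of sub-boxes.

Color $c$ by the set of members of $\mathcal V$ that miss $Y_c$. This coloring is Borel because $Z$ is $\sigma$-compact. By (F7), at most $(m-1)!$ colors occur on some Cantor set $P\subseteq P_1$. Pick one $c\subseteq P$ of each color. Some $V'\in\mathcal V$ misses all the chosen $Y_c$, so it belongs to every color occurring on $P$. The sets $P_i'=h_i(P)$ and the box $V'$ prove the claim.

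Enumerate the pairs $(Z,V)$ with $V$ a rational box, and start with the given Cantor set. At stage $n$, apply the claim to the $n$-th pair and the current Cantor sets. Then replace each of them by two disjoint Cantor subsets of diameter less than $2^{-n}$. Let $E$ be the intersection, over all stages, of the unions of the current sets. ∎

The next proposition is a version of the theorem of Friedman and Miller [FM] without o-minimality.

**Proposition 6.3.** *Let $\mathfrak R$ be as in Section 4, with $\Delta$ $\emptyset$-definable. Let $\emptyset\ne E\subseteq I$. Suppose that*
$$Z^E:=\operatorname{cl}\bigcup_{q\in E^m}Z_q$$
*is nowhere dense for every $\emptyset$-definable family $(Z_q)_{q\in I^m}$ of small subsets of $I^k$, for all $m,k\ge1$. Then $(\mathfrak R,E)^\#$ does not define $\mathbb N$.*

*Proof.* Let $\mathcal I_k$ consist of these sets $Z^E$. The families $\mathcal I_k$ are closed under finite unions and satisfy (S1).

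Consider a $\emptyset$-definable family $(Z_q)$ of small subsets of $I^{k+1}$. To check (S2) and rigidity we may enlarge the $Z_q$, so assume that $Z_q\supseteq I^k\times\{0,1,q_1\}$.

The operations $N(\cdot)$ and $N(\cdot,f)$ of Section 4 are given by fixed formulas. So for $\emptyset$-definable $f$, they turn $\emptyset$-definable families into $\emptyset$-definable families. Put $\rho(y,y')=|y-y'|$. Then some $N\in\mathcal I_k$ contains $N(Z_q)$ and $N(Z_q\cup Z_{q'},\rho)$ for all $q,q'\in E^m$.

*Step 1: $Z^E$ is laminated off $N$.* For a path $u$ avoiding $N$, let $\Sigma_u^0$ be the set of all lifts of $u$ to the individual sets $Z_q$ with $q\in E^m$. Let $\Sigma_u$ be its closure in the uniform norm. For $y,y'\in\Sigma_u$, $\varepsilon\in\Delta$ and any $t$,
$$|y(t)-y'(t)|<\varepsilon\ \Longrightarrow\ \|y-y'\|_\infty\le\varepsilon.\tag{2}$$
Indeed, Lemma 4.3 gives this on $\Sigma^0_u$, and it passes to limits.

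By (2), $\Sigma_u$ is totally bounded, hence compact, and evaluation at $t$ is injective on it. By Lemma 4.2, evaluation at $t$ therefore maps $\Sigma_u$ homeomorphically onto $F(u(t))$, where
$$F(v)=\operatorname{cl}\bigcup_{q\in E^m}(Z_q)_v.$$

We check that $F(v)=(Z^E)_v$ for $v\notin N$. One inclusion is clear. For the other, let $(v_j,y_j)\in Z_{q^j}$, with $q^j\in E^m$, converge to $(v,y)$. We may assume that all $v_j$ lie in a convex neighborhood of $v$ avoiding $N$. Let $u$ be the path with $u(0)=v$ and $u(1/j)=v_j$ that is affine in between. Choose $\sigma_j\in\Sigma^0_u$ with $\sigma_j(1/j)=y_j$. A subsequence converges uniformly to some $\sigma\in\Sigma_u$. Then $y=\sigma(0)\in F(v)$.

Thus, for every path $u$ avoiding $N$, the map $(t,\sigma)\mapsto(t,\sigma(t))$ is a homeomorphism
$$[0,1]\times\Sigma_u\longrightarrow\{(t,y):(u(t),y)\in Z^E\}.$$
In particular, all fibers of $Z^E$ over one component of $I^k\setminus N$ are homeomorphic. Some of these fibers have no interior, because $Z^E$ is closed and nowhere dense. So $\Sigma_u$ is totally disconnected. It follows that the lifts of $u$ to $Z^E$ are exactly the members of $\Sigma_u$. This proves Step 1, so $(\mathcal I_k)$ is a system.

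*Step 2: every nonempty $\emptyset$-definable compact $\Gamma\subseteq I^n$ is rigid.* Put $f=\operatorname{dist}(\cdot,\Gamma)$. Enlarge $N$ within $\mathcal I_k$ so that it contains $N(Z_{q^1}\cup\dots\cup Z_{q^n},f)$ for all $q^1,\dots,q^n\in E^m$.

Let $u$ avoid $N$, and let $x\in(\Sigma_u)^n$ satisfy $x(t_0)\in\Gamma$. Given $\varepsilon\in\Delta$, choose $x'\in(\Sigma_u^0)^n$ with $\|x-x'\|_\infty<\varepsilon$. Then $f(x'(t_0))<\varepsilon$. By Lemma 4.3, $f(x'(t))<\varepsilon$ for all $t$, and so $f(x(t))<2\varepsilon$. As $\varepsilon$ was arbitrary, $x(t)\in\Gamma$ for all $t$.

*Step 3: every subset of $E^n$ is rigid.* The constant functions with values in $E$ are lifts to $Z^E$. By Step 1, over a path avoiding $N$, any lift that takes a value in $E$ is constant.

By Corollary 3.2 and Proposition 3.1, the set $\mathbb Q\cap I$ is not $\emptyset$-definable in $(\mathfrak R,E)^\#$. Hence neither is $\mathbb N$. But $\mathbb N$ is the unique $X\subseteq[0,\infty)$ such that $X\cap[0,1)=\{0\}$ and $x\in X\Leftrightarrow x+1\in X$ for all $x\ge0$. So parameters can be quantified out of any definition of $\mathbb N$, and $\mathbb N$ is not definable at all. ∎

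*Proof of Theorem 4.* By (F5), after expanding those $\mathfrak R_i$ that are o-minimal, we may assume that none is o-minimal. Add to each a predicate for its closed set $\Delta\cup\{0\}$. The languages remain countable.

Take $K_0$ as in (F5), rescaled to lie in $I$. Apply Lemma 6.2 to all $\emptyset$-definable families of small sets in all the $\mathfrak R_i$, to obtain a Cantor set $E\subseteq K_0$. By Proposition 6.3 and (F5), the structure $(\mathfrak R,E)^\#$ does not define $\mathbb N$ for any $\mathfrak R$ listed in the theorem.

We finish with a variant of the encoding in [FKMS]. By Mycielski's theorem [K, 19.1], shrink $E$ to a $\mathbb Q$-linearly independent Cantor set. Then $T(x,y)=2+x+2y$ is injective on $E^2$.

Let $E^*$ be $E$ with the endpoints of its gaps removed. It is homeomorphic to the Baire space. Choose a non-Borel analytic $A\subseteq E$, and a relatively closed $C\subseteq E\times E^*$ whose projection is $A$. Since $E^*\cong E^*\times E^*$, we may take $C$ without isolated points. Then
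$$K=E\cup T(\operatorname{cl}C)$$
is a Cantor set.

The structure $(\overline{\mathbb R},K)$ defines $E=K\cap I$, then $E^*$, then $C=\{(x,y)\in E\times E^*:T(x,y)\in K\}$, and finally $A$. By Theorem 3, it is rich.

For each $\mathfrak R$ listed in the theorem, $(\mathfrak R,K)$ is a closed expansion and a reduct of $(\mathfrak R,E)^\#$. So it does not define $\mathbb N$, and Theorem 2 gives the remaining assertions. ∎

**Remark 6.4.** No single Cantor set $K$ works for all the structures $(\overline{\mathbb R},\alpha^{\mathbb Z}\cup\{0\})$ with $\alpha>1$, although none of them defines $\mathbb N$ [vdD]. Indeed, let $D$ be the set that Lemma 5.1 defines from $K$. For each open interval $J$, the set of $\lambda>0$ such that $\log D+\lambda\mathbb Z$ meets $J$ is open, and it is dense because $D$ is unbounded. By the Baire category theorem, there is $\alpha>1$ such that the countable set $D\cdot\alpha^{\mathbb Z}$ is dense in $(0,\infty)$. So $(\overline{\mathbb R},\alpha^{\mathbb Z},K)$ is not noiseless.

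## References

Numbering refers to the arXiv version where one is listed.

[B] A. Blass, *A partition theorem for perfect sets*, Proc. Amer. Math. Soc. 82 (1981), 271–277.

[BKSZ] M. Bojańczyk, E. Kelmendi, R. Stefański, G. Zetzsche, *Extensions of ω-regular languages*, Proceedings of LICS 2020.

[FH] M. Farris, P. Hieronymi, *Uniform bounds in d-minimal structures*, arXiv:2606.02316.

[FHW] A. Fornasiero, P. Hieronymi, E. Walsberg, *How to avoid a compact set*, Adv. Math. 317 (2017); arXiv:1612.00785.

[FKMS] H. Friedman, K. Kurdyka, C. Miller, P. Speissegger, *Expansions of the real field by open sets: definability versus interpretability*, J. Symbolic Logic 75 (2010), 1311–1325; arXiv:0812.0836.

[FM] H. Friedman, C. Miller, *Expansions of o-minimal structures by sparse sets*, Fund. Math. 167 (2001), 55–64.

[H] P. Hieronymi, *A tame Cantor set*, J. Eur. Math. Soc. 20 (2018); arXiv:1507.03201.

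[HM] P. Hieronymi, C. Miller, *Metric dimensions and tameness in expansions of the real field*, Trans. Amer. Math. Soc. 373 (2020), 849–874; arXiv:1510.00964.

[HW] P. Hieronymi, E. Walsberg, *Interpreting the monadic second order theory of one successor in expansions of the real line*, Israel J. Math. 224 (2018); arXiv:1601.04555.

[K] A. S. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.

[M] R. McNaughton, *Testing and generating infinite sequences by a finite automaton*, Information and Control 9 (1966), 521–530.

[vdD] L. van den Dries, *The field of reals with a predicate for the powers of two*, Manuscripta Math. 54 (1985), 187–195.

[W] E. Walsberg, *Externally definable quotients and NIP expansions of the real ordered additive group*, arXiv:1910.10572.
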